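\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title{Binomial sums, constant terms, and~the~minimality~of~creative~telescoping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that creative telescoping yields the recurrence of minimal order, and that this recurrence is irreducible, for every binomial sum of Ap\'ery type with positive arguments and any number of summations. For single sums all nonzero complex arguments are allowed, and the only possible exceptions are finite differences of polynomials of low degree. It follows that the order of any recurrence for such a sum is at least the number of its distinct saddle values. Franel's conjecture is a special case. We also determine the minimal order for all the generalized Ap\'ery numbers of Schmidt.
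\end{abstract}

\section{Introduction}

In the 1890s, Franel \cite{franel} found recurrences for the sums
\begin{equation}\label{eq:franel}
 A^{(s)}(n)=\sum_{k=0}^n\binom nk^s
\end{equation}
with $s=3,4$, and predicted the order $\lfloor(s+1)/2\rfloor$ for general $s$. Today such recurrences are produced by creative telescoping \cite{aeqb,wz}. Given a hypergeometric term $a(n,\bk)$, where $\bk=(k_1,\dots,k_d)$, one looks for an operator $P(n,N)$ with polynomial coefficients and for rational functions $R_j(n,\bk)$ such that
\begin{equation}\label{eq:ct}
 P(n,N)\,a=\Delta_1(R_1a)+\dots+\Delta_d(R_da).
\end{equation}
Here $N$ shifts $n$ to $n+1$, and $\Delta_j$ is the forward difference in $k_j$. Such a $P$ is called a \emph{telescoper} of $a$. For $d=1$, Zeilberger's algorithm finds a telescoper of least order.

The sum may nevertheless satisfy a shorter recurrence. The standard example, due to Paule and Schorn \cite{ps}, is
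\begin{equation}\label{eq:ps}
 \sum_{k=0}^n(-1)^k\binom nk\binom{bk}{n}=(-b)^n,
\end{equation}
for which the algorithm returns order $b-1$ when $b\ge2$. Van Hoeij \cite{vh} and Chen et al.\ \cite{chen} explain failures of this kind by symmetries and residues. Results in the positive direction are scarce; one is Schneider's \cite[Corollary~7.4]{schneider}, for certain sums whose bounds do not depend on $n$. Straub and Zudilin \cite{sz} used Ap\'ery limits to show that nonzero telescopers of $\binom nk^s$ have order at least $\lfloor(s+1)/2\rfloor$, and left open whether the minimal recurrence of \eqref{eq:franel} comes from a telescoper. Following Chyzak \cite[p.~52]{chyzak}, they asked for general conditions which ensure minimality. We give such conditions, and they can be read off from the summand.

Let $h>d\ge1$, let $z_1,\dots,z_d$ be nonzero complex numbers, and let $\ell_i,m_i$ be homogeneous linear forms in $n,k_1,\dots,k_d$ with integer coefficients. Put
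\begin{equation}\label{eq:sum}
 a(n,\bk)=z_1^{k_1}\cdots z_d^{k_d}\prod_{i=1}^h\binom{\ell_i}{m_i},
 \qquad
 A(n)=\sum_{k_1=0}^{\ell_1}\cdots\sum_{k_d=0}^{\ell_d}a(n,\bk).
\end{equation}
We say that this sum is of \emph{Ap\'ery type} if the following hold.
\begin{enumerate}
\item[(i)] Each summation has its own binomial coefficient: for $j\le d$, we have $m_j=k_j$, and $\ell_j$ involves only $n,k_1,\dots,k_{j-1}$.
\item[(ii)] For $n\ge0$, no upper limit met in \eqref{eq:sum} is negative, and all the $\ell_i$ are nonnegative on the range of summation.
\item[(iii)] At some point of the range, for some $n>0$, we have $0<m_i<\ell_i$ for all $i$.
\end{enumerate}
As usual, $\binom\ell m=0$ for integers $\ell\ge0$ and $m\notin[0,\ell]$. Thus a single sum of Ap\'ery type has the shape
\begin{equation}\label{eq:single}
 A(n)=\sum_{k=0}^{pn}\binom{pn}{k}z^k\prod_{i=2}^h\binom{\ell_i}{m_i}.
\end{equation}
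We call it \emph{exceptional} if $z=-1$ and the factors with $i\ge2$ that involve $k$ can be written as $\binom{\ell_i}{c_in}$, using $\binom\ell m=\binom\ell{\ell-m}$ if necessary, with $\sum c_i\le p$. An exceptional sum is, up to sign, the $pn$-th difference of a polynomial of degree at most $pn$. It is therefore evaluated at sight, as in \eqref{eq:ps}.

Throughout, an operator \emph{annihilates} a sequence if it does so for all large $n$. It is \emph{irreducible} if it is not a product of two operators of positive order over $\C(n)$.

\begin{theorem}\label{thm:main}
Let $A(n)$ be a sum \eqref{eq:sum} of Ap\'ery type. Suppose that $z_1,\dots,z_d$ are positive, or that $d=1$ and the sum is not exceptional. Then the telescopers of $a(n,\bk)$ are exactly the operators that annihilate $A(n)$. In particular, a telescoper of least order gives the minimal recurrence of $A(n)$. Moreover, this recurrence is irreducible.
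\end{theorem}

\begin{proof}
By Lemma~\ref{lem:regular}, the sum is regular in the sense of Section~\ref{sec:ct}. By Theorem~\ref{thm:transfer}, its minimal recurrence is then irreducible, and its annihilators form a maximal left ideal contained in the left ideal of telescopers. The latter ideal is proper by Lemma~\ref{lem:nonzero}, so the two coincide.
\end{proof}

\begin{example}
No genericity is assumed of the $z_j$. This matters, because the classical sums have special arguments, at which symmetries appear or the order drops. The theorem covers \eqref{eq:franel} for $s\ge2$, all the sums $\sum_k\binom nk^r\binom{n+k}k^s$ and $\sum_k\binom nk^r\binom{2k}k^s\binom{2n-2k}{n-k}^t$ with positive exponents, as well as
\[
 \sum_{k=0}^n\binom nk\binom{n-k}{2k}\binom{2k}k\binom{n+k}k\Bigl(-\frac1{27}\Bigr)^k,
 \qquad
 \sum_{k=0}^n\sum_{j=0}^k\binom nk\binom kj^3\binom{n+k}k .
\]
These last two are the Almkvist--Zudilin numbers divided by $3^n$ and the Schmidt--Strehl double sum for the Ap\'ery numbers.
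\end{example}

The proof also gives a general lower bound for the order. For $\kappa\in\C^d$, let $\rho_0(\kappa),\rho_1(\kappa),\dots,\rho_d(\kappa)$ be the limits of the rational functions
\[
 \frac{a(n+1,\bk)}{a(n,\bk)},\quad
 \frac{a(n,\bk+\mathbf e_1)}{a(n,\bk)},\quad\dots,\quad
 \frac{a(n,\bk+\mathbf e_d)}{a(n,\bk)}
\]
as $n\to\infty$ with $\bk=n\kappa$. A \emph{saddle point} is an isolated solution of $\rho_1=\dots=\rho_d=1$ for which none of $\ell_i$, $m_i$, $\ell_i-m_i$ vanishes at $(1,\kappa)$. We call $\rho_0(\kappa)$ its \emph{saddle value}.

\begin{theorem}\label{thm:lower}
Under the assumptions of Theorem~\ref{thm:main}, every recurrence with polynomial coefficients satisfied by $A(n)$ has order at least the number of distinct saddle values.
\end{theorem}

McIntosh \cite{mcintosh} bounds the order by the algebraic degree of $\lim A(n+1)/A(n)$, that is, by the number of conjugates of the dominant saddle value. Theorem~\ref{thm:lower} counts all saddle values, conjugate or not.

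\begin{example}
Let $s\ge2$. For \eqref{eq:franel}, the saddle values are $(1+\zeta)^s$ with $\zeta^s=1$, $\zeta\ne-1$, and there are $\lfloor(s+1)/2\rfloor$ of them. With Stoll's upper bound \cite{stoll}, this gives Franel's conjecture. By Theorem~\ref{thm:main}, the Ap\'ery limits found in \cite{sz} belong to the minimal recurrence, as predicted in \cite{cs}. Likewise, de Bruijn's sums $\sum_k(-1)^k\binom{2n}k^s$ have the saddle values $(1+\zeta)^{2s}$ with $\zeta^s=-1$, $\zeta\ne-1$, and so require order at least $\lfloor s/2\rfloor$.

For a multiple sum, take $\sum\binom{n}{k_0,\dots,k_d}^s$ with a prime $s>d+1$. Its saddle values are $(\zeta_0+\dots+\zeta_d)^s$ with $\zeta_j^s=1$. They correspond to multisets of $d+1$ roots of unity up to rotation, so the order is at least $\frac1s\binom{s+d}{d+1}$.
\end{example}

One consequence is that recurrences as short as Ap\'ery's are sporadic.

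\begin{corollary}\label{cor:growth}
Fix the forms $\ell_i,m_i$ of a single sum of Ap\'ery type, with no $m_i$ proportional to $\ell_i$. There is $c>0$ such that, for all but finitely many $(e_1,\dots,e_h)\in\Z_{>0}^h$ and for all $z\ne0$, every recurrence for
$\sum_{k=0}^{\ell_1}z^k\prod_i\binom{\ell_i}{m_i}^{e_i}$
has order at least $c\,(e_1+\dots+e_h)$.
\end{corollary}

We also settle the analogue of Franel's problem for Schmidt's generalization \cite{schmidt} of the Ap\'ery numbers; see \cite{jd} for an earlier lower bound in this circle of questions.

\begin{theorem}\label{thm:schmidt}
Let $r\ge1$. The minimal recurrence of $\sum_{k=0}^n\binom nk^r\binom{n+k}k^r$ has order $2r$ if $r$ is odd, and order $2r-2$ if $r$ is even.
\end{theorem}

\begin{remark}
We begin by writing $A(n)$ as the constant term of $f^n$ for a Laurent polynomial $f$. This is Egorychev's method \cite{egorychev}, and the elimination of variables involved is a case of the geometric reduction of \cite{bls}. It is a familiar consequence of Deligne's semisimplicity theorem that the holomorphic form of a family of Calabi--Yau varieties lies in one irreducible summand of the cohomology. For Laurent polynomials, irreducibility of the minimal differential equation is stated without proof in \cite[Remark~3.4]{ccggk}. The level sets of our $f$ may be very singular at infinity, and may carry many holomorphic forms. We therefore replace the Calabi--Yau condition by a Liouville theorem on the ambient torus (Lemma~\ref{lem:liouville}), which needs no nondegeneracy. We then turn the resulting exact forms into the certificates $R_j$ of \eqref{eq:ct}.
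\end{remark}

\section{Recurrences for constant terms}\label{sec:const}

In this section, $f$ is a complex Laurent polynomial in $u_1,\dots,u_q$, $q\ge1$, whose Newton polytope contains the origin in its interior. We write $\ct$ for the constant term, and
\[
 G=(\C^\times)^q,\qquad \theta_i=u_i\frac{\partial}{\partial u_i},\qquad
 \Omega=\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_q}{u_q},\qquad
 \cR=\C[n]\langle N,N^{-1}\rangle .
\]
Let $U\subset G$ be a nonempty affine open set on which $f$ has no zero, and let $\cO(U)$ be its ring of regular functions. The quotient
\begin{equation}\label{eq:MU}
 \cM_U=\cO(U)[n]\Big/\sum_{i=1}^q\Bigl(\theta_i+n\frac{\theta_if}{f}\Bigr)\cO(U)[n]
\end{equation}
is a left $\cR$-module under $N\,g(n)=f\,g(n+1)$. The class $[g]$ should be thought of as the form $gf^n\Omega$ modulo exact forms.

\begin{theorem}\label{thm:const}
The class $[1]\in\cM_U$ generates a simple $\cR$-module, and it has the same annihilator as the sequence $\ct f^n$. In particular, this annihilator is a maximal left ideal of $\cR$, and the minimal recurrence of $\ct f^n$ is irreducible.
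\end{theorem}

We start with two elementary estimates. The first is of a kind that is standard in the study of Mahler measures.

\begin{lemma}\label{lem:moment}
Let $L\ge1$ and $0<\beta<1/L$. Let $g$ be a Laurent polynomial in $q$ variables whose exponents in each variable lie in an interval of length $L$. For every nonzero coefficient $c$ of $g$, the mean value of $|g|^{-\beta}$ on the unit torus is at most $C|c|^{-\beta}$, where $C$ depends only on $L$, $\beta$, $q$.
\end{lemma}

\begin{proof}
For $q=1$, write $g=c_0u^e\prod_{j=1}^{L'}(u-\alpha_j)$ with $L'\le L$ and $\alpha_j\ne0$. We have $|c|\le2^L|c_0|\prod_j\max(1,|\alpha_j|)$. With $\zeta_j=\alpha_j/|\alpha_j|$, we also have
$|u-\alpha_j|\ge\frac12\max(1,|\alpha_j|)\,|u-\zeta_j|$ for $|u|=1$. Hence $|g(u)|\ge4^{-L}|c|\prod_j|u-\zeta_j|$. The claim follows from H\"older's inequality, since $|u-1|^{-\beta L'}$ is integrable on the circle. For $q>1$, integrate first over $u_1$, using the coefficient of $g$ with respect to $u_1$ in which $c$ occurs, and apply induction to that coefficient.
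\end{proof}

Let $\mu=|\Omega\wedge\overline\Omega|$, which is a Haar measure on $G$.

\begin{lemma}\label{lem:liouville}
As $R\to\infty$, we have $\mu\{|f|\le R\}=O(\log^qR)$. Conversely, if $g$ is holomorphic on a nonempty Zariski open subset of $G$ and
\begin{equation}\label{eq:growth}
 \int_{|f|\le R}|g|^2\,d\mu=O(\log^qR),
\end{equation}
then $g$ is constant.
\end{lemma}

\begin{proof}
For $x\in\R^q$, let $T_x$ be the torus $|u_i|=e^{x_i}$. Since the origin is interior to the Newton polytope, there are $c,\delta>0$ such that, on each $T_x$, some term of $f$ has modulus at least $ce^{\delta|x|}$. By Lemma~\ref{lem:moment} and Markov's inequality, the proportion of $T_x$ on which $|f|\le R$ is at most $\min\bigl(1,C(Re^{-\delta|x|})^\beta\bigr)$. Integration over $x$ gives the first claim.

By \eqref{eq:growth}, $g$ is locally square-integrable on $G$. It therefore extends holomorphically to $G$, and has a Laurent expansion $\sum g_\nu u^\nu$. There is $c'>0$ such that, for large $R$, we have $|f|\le R$ on all $T_x$ with $|x|\le c'\log R$. Parseval's identity now gives
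\[
 |g_\nu|^2\int_{|x|\le c'\log R}e^{2\langle\nu,x\rangle}\,dx=O(\log^qR).
\]
For $\nu\ne0$, the integral grows at least like a positive power of $R$, so $g_\nu=0$.
\end{proof}

We next state the two results from Hodge theory that we use. Let $X$ be a smooth connected variety of dimension $q$, with sheaf of $q$-forms $\omega_X$. Let $\pi\colon X\to\C^\times$ be a surjective projective morphism, smooth over a nonempty Zariski open set $S$. The groups $H^{q-1}(X_t,\C)$, $t\in S$, form a local system $\V$ carrying a polarized variation of Hodge structure. On $H^{q-1,0}(X_t)$, the Hodge metric is $\|\omega\|^2=\int_{X_t}|\omega\wedge\overline\omega|$, up to a constant.

\begin{enumerate}
\item[(D)] (Deligne \cite[1.12--1.13]{deligne}.) $\V$ is a direct sum of irreducible local systems $\V_j$, each compatible with the Hodge decomposition. By passing to orthogonal complements one at a time, the $\V_j$ may be taken pairwise orthogonal for the Hodge metric.
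\item[(S)] (Saito \cite[5.1.6 and Th\'eor\`eme~5.3.1]{saito}; see also \cite[Example~5.2]{popa}.) The direct image $\cM=\mathcal H^0\pi_+\omega_X$ is a regular holonomic right $\mathcal D$-module on $\C^\times$. The natural map identifies $\pi_*\omega_X$ with the lowest step $F_{-q}\cM$ of its Hodge filtration. There is a decomposition $\cM=\cM'\oplus\cM''$ of \emph{filtered} $\mathcal D$-modules, where $\cM''$ has finite support and $\cM'$ is the intermediate extension of the Gauss--Manin connection of $\V$.
\end{enumerate}
Together they show that $\cM'=\bigoplus_j\cM_j$, where $\cM_j$ is the intermediate extension of the connection of $\V_j$. Each $\cM_j$ is a simple $\mathcal D$-module and has no nonzero section of finite support.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:const}}]
By resolution of singularities, $f\colon U\to\C^\times$ extends to a morphism $\pi\colon X\to\C^\times$ as above, with $U$ open in $X$. By Lemma~\ref{lem:liouville}, $\Omega$ is locally square-integrable on $X$. Hence it has no pole along $X\setminus U$, and defines a global section of $\pi_*\omega_X\subset\cM$. We claim that this section lies in a single $\cM_j$.

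The sheaf $\pi_*\omega_X$ is torsion-free, so its summand $F_{-q}\cM''$ is zero. Thus $\Omega$ lies in $\cM'$. Over $S$, write $\Omega=\frac{dt}t\wedge\omega$ with $\omega(t)\in H^{q-1,0}(X_t)$, and decompose $\omega=\sum_j\omega_j$ according to (D). The projections are flat and respect Hodge types, so each $\omega_j$ is a holomorphic section of the bundle $H^{q-1,0}$. It corresponds to a holomorphic $q$-form $\frac{dt}t\wedge\omega_j=g_j\Omega$ on $\pi^{-1}(S)$, where $g_j$ is holomorphic on $U\cap f^{-1}(S)$. By orthogonality, $\|\omega_j(t)\|\le\|\omega(t)\|$ for all $t\in S$. Fubini's theorem then gives
\[
 \int_{|f|\le R}|g_j|^2\,d\mu\le\mu\{|f|\le R\}=O(\log^qR).
\]
By Lemma~\ref{lem:liouville}, every $g_j$ is constant. So all the $\omega_j$ are proportional to $\omega$, and only one of them is nonzero. The other components of $\Omega$ in $\bigoplus_j\cM_j$ vanish on $S$, hence everywhere. This proves the claim.

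We now restrict to $U$. Let $\mathcal D=\C[t^{\pm1}]\langle\vartheta\rangle$, where $\vartheta=t\frac{d}{dt}$. As $U$ is affine, the module of global sections of $\mathcal H^0f_+\omega_U$ is the top cohomology of the complex $\Omega^\bullet(U)\otimes_{\C[t^{\pm1}]}\mathcal D$, whose differential is
\[
 \xi\otimes Q\longmapsto d\xi\otimes Q+\frac{df}f\wedge\xi\otimes\vartheta Q .
\]
Writing $n^jg$ for $g\Omega\otimes\vartheta^j$ identifies this cohomology with $\cM_U$. Right multiplication by $\vartheta$ and by $t$ becomes the action of $n$ and of $N$. The restriction map $\cM\to\mathcal H^0f_+\omega_U$ is $\mathcal D$-linear and takes $\Omega$ to $[1]$. By the claim, $\cR\cdot[1]$ is therefore simple or zero.

Finally, choose a torus $T_x\subset U$; it suffices that one monomial dominates, on $T_x$, a nonzero Laurent polynomial vanishing on $G\setminus U$. Send $g\in\cO(U)[n]$ to the sequence of mean values of $g(n)f^n$ on $T_x$. Derivatives $\theta_i(gf^n)$ have mean zero, so we obtain an $\cR$-linear map from $\cM_U$ to sequences modulo eventually zero sequences. It takes $[1]$ to $\ct f^n$.

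Duistermaat and van der Kallen \cite{dvdk} proved that, if all positive powers of a complex Laurent polynomial have constant term zero, then its Newton polytope misses the origin. Applied to the powers of $f$, this shows that $\ct f^n\ne0$ for infinitely many $n$. Our map is thus nonzero on $\cR\cdot[1]$, and hence injective on it. So the two annihilators agree. The simple module $\cR\cdot[1]$ has no $\C[n]$-torsion and stays simple after extension to $\C(n)$, which means that the minimal recurrence is irreducible.
\end{proof}

\section{Proof of the minimality of telescopers}\label{sec:ct}

Fix a sum \eqref{eq:sum} of Ap\'ery type. We attach a variable $u_i$ to each of its $h$ binomial coefficients, and let $B$ be the $\C$-algebra generated by all $u_i^{\pm1}$ and $(1+u_i)^{-1}$. Since the forms are homogeneous, there are units $\phi_0,\dots,\phi_d$ of $B$ such that
\begin{equation}\label{eq:Phi}
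 \Phi=z_1^{k_1}\cdots z_d^{k_d}\prod_{i=1}^h\frac{(1+u_i)^{\ell_i}}{u_i^{m_i}}
 =\phi_0^n\phi_1^{k_1}\cdots\phi_d^{k_d}.
\end{equation}
By (i), we have $\phi_j=\psi_j/u_j$ for $1\le j\le d$, where $\psi_j$ involves only $u_{j+1},\dots,u_h$. We can therefore solve the equations $\phi_d=1,\dots,\phi_1=1$ in turn:
\[
 u_j=w_j,\qquad w_j=\psi_j(w_{j+1},\dots,w_d,u_{d+1},\dots,u_h).
\]
This defines nonzero rational functions $w_j$ of $u_{d+1},\dots,u_h$, provided that none of them is the constant $-1$. Assume this for the moment. Then
\[
 B/(\phi_1-1,\dots,\phi_d-1)=\cO(U)
\]
for a nonempty affine open subset $U$ of the torus $G$ with coordinates $u_{d+1},\dots,u_h$. Let $f\in\cO(U)^\times$ be the image of $\phi_0$. For $n\ge0$,
\begin{equation}\label{eq:fn}
 f^n=\sum_{k_1=0}^{\ell_1}\cdots\sum_{k_d=0}^{\ell_d}\;
 \prod_{j=1}^d\binom{\ell_j}{k_j}z_j^{k_j}\prod_{i=d+1}^h\frac{(1+u_i)^{\ell_i}}{u_i^{m_i}}.
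\end{equation}
Indeed, if the sums are evaluated from the inside out, the sum over $k_j$ is $\sum\binom{\ell_j}{k_j}w_j^{k_j}=(1+w_j)^{\ell_j}$, and what remains at the end is the image of $\phi_0^n$. By (ii) and \eqref{eq:fn}, $f$ is a Laurent polynomial and $A(n)=\ct f^n$.

We call the sum \emph{regular} if no $w_j$ equals $-1$ and the origin is interior to the Newton polytope of $f$. The next theorem allows arbitrary complex arguments.

\begin{theorem}\label{thm:transfer}
For a regular sum of Ap\'ery type, the annihilator of $A(n)$ is a maximal left ideal of $\cR$, and the minimal recurrence is irreducible. Every annihilating operator is a telescoper of $a$. The terms $R_ja$ in \eqref{eq:ct} can be taken to be $\C[n]$-linear combinations of the contiguous terms
\begin{equation}\label{eq:contig}
 z_1^{k_1}\cdots z_d^{k_d}\prod_{i=1}^h\binom{\ell_i+\alpha_i}{m_i+\beta_i},\qquad\alpha_i,\beta_i\in\Z .
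\end{equation}
\end{theorem}

\begin{proof}
The first sentence is Theorem~\ref{thm:const}. By (iii), the forms $\ell_i$, $m_i$, $\ell_i-m_i$ are nonzero, so each term \eqref{eq:contig} is a well-defined element of $\C(n,\bk)\,a$. Define a $\C[n,\bk]$-linear map
\[
 E\colon B[n,\bk]\longrightarrow\C(n,\bk)\,a
\]
by sending $\prod_i(1+u_i)^{\alpha_i}u_i^{-\beta_i}$ to \eqref{eq:contig}. The linear relations among these monomials $g$ are spanned by $(1+u_i)g=g+u_ig$. These go to Pascal's rule, so $E$ is well defined. From \eqref{eq:Phi} we get
\begin{equation}\label{eq:E1}
 E\bigl((\phi_j-1)g\bigr)=\Delta_jE(g)\quad(g\in B[n],\ 1\le j\le d),
 \qquad E(\phi_0^e)=N^ea .
\end{equation}
The identity $L\binom{L-1}{M-1}=M\binom LM$, applied to monomials, gives
\begin{equation}\label{eq:E2}
 E\bigl(\Phi^{-1}\theta_i(g\Phi)\bigr)=0\qquad(g\in B[n],\ 1\le i\le h).
\end{equation}

For $i>d$, we lift the derivation $\theta_i$ of $\cO(U)$ to the derivation
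\[
 D_i=\theta_i+\sum_{j=1}^dc_{ij}\theta_j,\qquad c_{ij}=\frac{D_i\psi_j}{\psi_j},
\]
of $B$. As $\psi_j$ involves only $u_{j+1},\dots,u_h$, this defines $c_{id},\dots,c_{i1}$ recursively, and $c_{ij}$ too involves only $u_{j+1},\dots,u_h$. By construction, $D_i\phi_j=0$ for $1\le j\le d$. Moreover $\theta_jc_{ij}=0$, so that $D_i(g\Phi)=\theta_i(g\Phi)+\sum_j\theta_j(c_{ij}g\Phi)$. Hence \eqref{eq:E2} yields
\begin{equation}\label{eq:E3}
 E\Bigl(D_ig+n\frac{D_i\phi_0}{\phi_0}\,g\Bigr)=0\qquad(g\in B[n],\ i>d).
\end{equation}

Let $P=\sum_ep_e(n)N^e$ annihilate $A(n)$. By Theorem~\ref{thm:const}, $P[1]=0$ in $\cM_U$. Lifting this relation to $B[n]$, we find $g_1,\dots,g_h\in B[n]$ with
\[
 \sum_ep_e(n)\phi_0^e=\sum_{j=1}^d(\phi_j-1)g_j+\sum_{i=d+1}^h\Bigl(D_ig_i+n\frac{D_i\phi_0}{\phi_0}\,g_i\Bigr).
\]
Applying $E$ and using \eqref{eq:E1} and \eqref{eq:E3}, we obtain $Pa=\sum_{j=1}^d\Delta_jE(g_j)$.
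\end{proof}

\begin{lemma}\label{lem:regular}
The sums in Theorem~\ref{thm:main} are regular.
\end{lemma}

\begin{proof}
Suppose that the $z_j$ are positive. Then the $w_j$ are positive at positive points, and there is no cancellation in \eqref{eq:fn}. For a point as in (iii), the Newton polytope of $f^n$ thus contains the box $\prod_{i>d}[-m_i,\ell_i-m_i]$, which has the origin in its interior.

Now consider a single sum \eqref{eq:single}, and write $\prod_{i\ge2}(1+u_i)^{\ell_i}u_i^{-m_i}=F_0^nF_1^k$. Then $w_1=zF_1$ and $f=F_0(1+zF_1)^p$. For a real vector $x\ne0$, let $\deg_x$ be the degree of rational functions when $u_i$ has weight $x_i$, with $\deg_x0=-\infty$. If the sum is not regular, then $\deg_xf\le0$ for some $x$. Replacing $u_i$ by $1/u_i$ exchanges $m_i$ with $\ell_i-m_i$, so we may assume that all $x_i\le0$.

At a point as in (iii), we have $0<k<pn$ and $\deg_x(F_0^nF_1^k)=\sum_{i\ge2} m_i|x_i|>0$. Hence $\deg_xF_0+p\max(0,\deg_xF_1)>0$, and so $\deg_x(1+zF_1)<\max(0,\deg_xF_1)$. This forces the leading form of $zF_1$, namely
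\[
 z\prod_{i\ge2}u_i^{-m_i(0,1)}\prod_{x_i=0}(1+u_i)^{\ell_i(0,1)},
\]
to equal $-1$. Therefore $z=-1$ and $m_i=c_in$ with $c_i>0$ for all $i\ge2$. Also, $x_i<0$ on the set $I$ of those $i\ge2$ for which $\ell_i$ involves $k$. If $I$ is empty, the sum is exceptional. Otherwise, $1-F_1$ is a power series in the $u_i$, $i\in I$, which begins with $-\sum_{i\in I}\ell_i(0,1)u_i$. Thus
\[
 0\ge\deg_xf=\sum_{i\ge2}c_i|x_i|-p\min_{i\in I}|x_i| .
\]
It follows that $\sum_{i\in I}c_i\le p$, and again the sum is exceptional.
\end{proof}

It remains to show that $1$ is not a telescoper. This needs an argument, because the $R_j$ may have poles in the range of summation. We use the gamma function to regard $a(n,\bk)$ as a meromorphic function of $\bk$.

\begin{lemma}\label{lem:nonzero}
For the sums in Theorem~\ref{thm:main}, there are no rational functions $R_j$ with $a=\sum_j\Delta_j(R_ja)$.
\end{lemma}

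\begin{proof}
Suppose that there are. For $d=1$ we argue as in \cite[Section~2]{sz}. By Lemma~\ref{lem:regular} and Theorem~\ref{thm:const}, we can fix an integer $n>0$ such that $A(n)\ne0$ and $R_1(n,k)$ is defined as a rational function of $k$. Each factor $\binom{\ell_i}{m_i}$ is holomorphic at integers $k$, since $\ell_i<0$ implies $m_i<0$ or $\ell_i-m_i<0$. So $a(n,k)$ vanishes at integers $k\notin[0,pn]$, and $R_1a$ vanishes at all integers of large modulus. Sum the identity over the points $k+t$ with $|k|\le M$, for large $M$, and let $t\to0$. We obtain $A(n)=0$, a contradiction.

Now let $d$ be arbitrary and the $z_j$ positive. Evaluate all forms at $(1,\kappa)$, and let $K\subset\R^d$ be the compact polytope on which $0\le m_i\le\ell_i$ for all $i$. By (iii), its interior is nonempty and is given by the strict inequalities. On $K$, consider the continuous function
\[
 \eta(\kappa)=\sum_j\kappa_j\log z_j+\sum_i\bigl(\ell_i\log\ell_i-m_i\log m_i-(\ell_i-m_i)\log(\ell_i-m_i)\bigr),
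\]
in which every summand is concave. We claim that its maximum $\eta^*$ is not attained on the boundary. At a boundary point, let $i$ be the least index with $m_i\in\{0,\ell_i\}$. By (ii), the nonzero affine function $\ell_i$ is nonnegative on the open set where $0<\kappa_j<\ell_j$ for all $j\le\min(i-1,d)$. Hence $\ell_i>0$ at our point. If we move a small distance $\varepsilon$ towards an interior point, the $i$-th summand gains at least a constant times $\varepsilon\log(1/\varepsilon)$, while by concavity the others lose at most $O(\varepsilon)$. This proves the claim. Shrinking $K$ slightly, we obtain a polytope $K'$ in its interior such that $\eta^*$ is attained inside $K'$ and $\eta\le\eta^*-\delta$ on $\partial K'$, for some $\delta>0$.

Let $Q(n,\bk)$ be a common denominator of the $R_j$, and let $c(n)\ne0$ be the coefficient in $Q$ of a monomial of top total degree in $\bk$. Put $\mathbf t=(v_1+v_1^{-1},\dots,v_d+v_d^{-1})$. For each $\bk$, the number $c(n)$ is a coefficient of the Laurent polynomial $Q(n,\bk+\mathbf t)$ in $v_1,\dots,v_d$. We apply Lemma~\ref{lem:moment} and sum over the $O(n^d)$ integer points $\bk\in nK$. For each large $n$, this gives a $\mathbf t\in[-2,2]^d$ such that $|Q(n,\bk+\mathbf t)|\ge n^{-O(1)}$ for all these $\bk$ at once.

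Sum the identity $a=\sum_j\Delta_j(R_ja)$ over the points $\bk+\mathbf t$ with $\bk\in\Z^d\cap nK'$. The terms on the left are positive, and by Stirling's formula their sum is $e^{n\eta^*+o(n)}$. The right side telescopes to $O(n^d)$ terms at bounded distance from the boundary of $nK'$, so its modulus is at most $e^{n(\eta^*-\delta)+o(n)}$. This is again a contradiction.
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\section{Lower bounds for arbitrary recurrences}\label{sec:lower}

Write a nonzero recurrence operator as
\begin{equation}\label{eq:chi}
 P=n^\gamma\chi(N)+n^{\gamma-1}\chi_1(N)+\cdots
\end{equation}
with polynomials $\chi\ne0,\chi_1,\dots$. The order of $P$ is at least the number of nonzero roots of $\chi$, counted with multiplicity.

\begin{lemma}\label{lem:critical}
Let $f$ be as in Section~\ref{sec:const}, and let $P$ annihilate $\ct f^n$. If $u^*\in G$ is an isolated critical point of $f$ with $f(u^*)\ne0$, then $\chi(f(u^*))=0$.
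\end{lemma}

\begin{proof}
Let $\alpha=df/f$ and $\nabla=d+n\,\alpha\wedge{}$, so that $\nabla^2=0$. By Theorem~\ref{thm:const} with $U=\{f\ne0\}$,
\[
 \bigl(n^\gamma\chi(f)+n^{\gamma-1}\chi_1(f)+\cdots\bigr)\Omega=\nabla\xi,
 \qquad \xi=\sum_{i\le e}n^i\xi_i .
\]
We regard the $\xi_i$ as germs of $(q-1)$-forms at $u^*$, and allow finitely many negative powers of $n$. If $e\ge\gamma$, then $\alpha\wedge\xi_e=0$. The critical point is isolated, so the coefficients of $\alpha$ form a regular sequence, and exactness of the Koszul complex gives $\xi_e=\alpha\wedge\xi'$. Subtracting $\nabla(n^{e-1}\xi')$ from $\xi$ lowers $e$. We may thus assume $e\le\gamma-1$. Then $\chi(f)\Omega=\alpha\wedge\xi_{\gamma-1}$, which vanishes at $u^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:lower}}]
Evaluate the forms at $(1,\kappa)$ and put $u_i(\kappa)=m_i/(\ell_i-m_i)$ for $1\le i\le h$. The quotient of \eqref{eq:contig} by $a$ tends to the value of $\prod_i(1+u_i)^{\alpha_i}u_i^{-\beta_i}$ at $u(\kappa)$. Hence $\rho_j(\kappa)=\phi_j(u(\kappa))$ for $0\le j\le d$. Furthermore, the form
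\begin{equation}\label{eq:lagrange}
 d\log\phi_0+\sum_{j=1}^d\kappa_j\,d\log\phi_j=\sum_{i=1}^h\Bigl(\frac{\ell_iu_i}{1+u_i}-m_i\Bigr)\frac{du_i}{u_i}
\end{equation}
vanishes exactly at $u=u(\kappa)$. So a saddle point $\kappa$ gives a critical point $u(\kappa)$ of $f=\phi_0$ on $U=\{\phi_1=\dots=\phi_d=1\}$, with Lagrange multipliers $\kappa_j$ and critical value $\rho_0(\kappa)\ne0$. The forms $d\log\phi_1,\dots,d\log\phi_d$ are everywhere independent, so the multipliers depend continuously on the critical point. Any nearby critical point therefore comes from a nearby solution of $\rho_1=\dots=\rho_d=1$. Thus $u(\kappa)$ is isolated, and Lemma~\ref{lem:critical} shows that $\chi(\rho_0(\kappa))=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:growth}}]
Constants in this proof depend only on the forms. If $\sum e_i>p+1$, the sum is not exceptional. The zeros and poles of $\rho_1$ in $\C$ lie in a fixed finite subset of $\R$, and
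\[
 \frac{\rho_1'}{\rho_1}=-\sum_ie_i\frac{(\ell_im_i'-m_i\ell_i')^2}{\ell_im_i(\ell_i-m_i)},
\]
where primes denote derivatives in $\kappa$. At a point $\kappa=k/n$ as in (iii), every fraction on the right is positive, while the left side is $O(\deg\rho_1)$. Hence $\deg\rho_1$ is at least a positive constant times $\sum e_i$.

Consider the curve $|\rho_1|=1$ on the Riemann sphere. The form $d\log\rho_1$ has $O(1)$ poles, all simple, and hence $O(1)$ zeros with multiplicity. By Rolle's theorem, the curve has $O(1)$ real points. Remove from the curve these zeros, the real points and $\infty$. At each removed point $\rho_1$ has local degree $O(1)$, so $\deg\rho_1-O(1)$ saddle points remain. By \eqref{eq:lagrange}, $d\log\rho_0=-\kappa\,d\log\rho_1$, and along the curve this gives
\[
 d\log|\rho_0|=\operatorname{Im}\kappa\;d\arg\rho_1 .
\]
So $|\rho_0|$ is strictly monotone on each remaining component. In particular, the components are arcs ending at removed points, and there are $O(1)$ of them. One arc carries a fixed proportion of the remaining saddle points, and their saddle values are distinct. It remains to apply Theorem~\ref{thm:lower}.
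\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:schmidt}}]
Let $M$ be the claimed order; note that $M\ge r$. For the upper bound, we refine the counting argument of \cite{mz}. Put
\[
 H=\Bigl(\frac{(n+k)!}{k!^2\,(n+M-k)!}\Bigr)^r .
\]
For $0\le j\le M$, the quotient $a(n+j,k)/H$ is a polynomial in $k$ of degree $rM$. For $X\in\C(n)[k]$, we have $\Delta_k(k^{2r}XH)=(TX)H$, where
\[
 TX=(n+k+1)^r(n+M-k)^rX(k+1)-k^{2r}X(k).
\]
The map $T$ is injective, since for $X\ne0$ the two terms have different numbers of integer roots, counted with multiplicity. Let $e=r(M-1)$. Then $T$ takes polynomials of degree at most $e$ to polynomials of degree at most $e+M$. This is clear for odd $r$. For even $r$, it follows from $Tk^j=(j-e)k^{j+2r-1}+\text{lower terms}$. The cokernel of this map has dimension $M$, and $rM\le e+M$. The $M+1$ polynomials $a(n+j,k)/H$ are therefore dependent in it. This gives a nonzero telescoper of order at most $M$, which annihilates the sum by Theorem~\ref{thm:main}.

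For the lower bound, let $P$ as in \eqref{eq:chi} annihilate the sum. In terms of $y=1/\kappa$, we have $\rho_1=(y^2-1)^r$ and $\rho_0=(y+1)^r/(y-1)^r$. The saddle points are given by $y^2=1+\zeta$ with $\zeta^r=1$, $\zeta\ne-1$. There are $M$ of them, and their values $\lambda=(y+1)^{2r}$ are roots of $\chi$. Since $|y+1||y-1|=1$, the number $|\lambda|$ determines $y$ up to complex conjugation. It therefore suffices to show that $\lambda$ is a multiple root of $\chi$ whenever $y\ne\bar y$ have the same value $\lambda$.

In that case, $\tau=(\bar y+1)/(y+1)$ is a root of unity other than $1$. So is $\sigma=\bar y/y$, because $\sigma^2=\zeta^{-1}$. From $(\sigma-\tau)y=\tau-1$ we see that $y$ lies in a cyclotomic field. Hence $y\bar y=\sigma+\sigma^{-1}$ is totally positive. The only roots of unity all of whose conjugates have positive real part are those of order $1$ or $6$. Thus $\zeta$ has order $3$, so that $r\ge3$ and $\kappa^4-\kappa^2+1=0$.

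We separate $\kappa$ from $\bar\kappa$ by the next term of the saddle point expansion. For $x$ near $\kappa$, Stirling's series gives
\[
 a(n,nx)\sim(2\pi n)^{-r}e^{rn\eta(x)+rg(x)}\Bigl(1-\frac{r}{12\,v(x)\,n}+\cdots\Bigr),
\]
where now $\eta=(1+x)\log(1+x)-2x\log x-(1-x)\log(1-x)$ and
\[
 g=\frac12\log\frac{1+x}{x^2(1-x)},\qquad v=-\frac1{\eta''}=\frac{x(1-x^2)}2 .
\]
Choose $\nu\in\Z$ such that $\kappa$ is a critical point of $r\eta(x)+2\pi i\nu x$, and let $\Gamma$ be a short arc of steepest descent through $\kappa$. By Laplace's method,
\[
 I_\kappa(n)=\int_{n\Gamma}a(n,k)e^{2\pi i\nu k}\,dk\sim C_\kappa\lambda^nn^{1/2-r}\Bigl(1+\frac{c(\kappa)}n+\cdots\Bigr),
\]
with $C_\kappa\ne0$ and
\[
 c=r\Bigl(\frac{vg'^2}2-\frac1{12v}\Bigr)+\frac{(vg')'}2+\frac1r\Bigl(\frac{v''}8-\frac{v'^2}{24v}\Bigr).
\]
Here $vg'=(x^2+x-1)/2$. Using $\kappa^4=\kappa^2-1$, which gives $v(\kappa)=1/(2\kappa)$, we find
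\[
 c(\kappa)=-r\Bigl(\frac12+\frac\kappa6\Bigr)+\frac{2\kappa+1}4-\frac{10\kappa+3\kappa^3}{48r}.
\]
We may assume $\operatorname{Im}\kappa=1/2$, so that $\kappa^3=i$. Then $\operatorname{Im}c(\kappa)=-(r-1)(r-2)/(12r)\ne0$, and hence $c(\kappa)\ne c(\bar\kappa)$.

By Theorem~\ref{thm:transfer}, $Pa$ is the difference of a combination of terms \eqref{eq:contig}. Multiply this relation by $e^{2\pi i\nu k}$ and integrate over $n\Gamma$. The right side contributes only near the endpoints, and so does the change of contour from $n\Gamma$ to $(n+j)\Gamma$. Hence $PI_\kappa(n)$ is exponentially smaller than $|\lambda|^n$, and likewise for $\bar\kappa$. The expansions of $I_\kappa$ and of $I_\kappa/C_\kappa-I_{\bar\kappa}/C_{\bar\kappa}$ thus give formal solutions $\lambda^nn^\beta(1+O(1/n))$ of $P$, with $\beta=\frac12-r$ and with $\beta=-\frac12-r$. Substituting such a solution into \eqref{eq:chi} gives $\chi(\lambda)=0$ and
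\[
 \beta\lambda\chi'(\lambda)+\chi_1(\lambda)=0 .
\]
As this holds for two values of $\beta$, we conclude that $\chi'(\lambda)=0$.
\end{proof}

\section{Conclusions}

For the sums of Theorem~\ref{thm:main}, a telescoper of least order needs no further check of minimality. It is also an invariant of the sequence: two such representations of the same sequence have the same telescopers, even if they involve different numbers of summations. Among single sums of Ap\'ery type, minimality can fail only for the finite differences that generalize \eqref{eq:ps}.

Some restriction on the summand is necessary. For instance, the forms cannot be allowed arbitrary constant terms: the sum $\sum_k(-1)^k\binom{2n+1}k^2$ vanishes, while its minimal telescoper has order $1$ \cite{chen}. In our setting, shifting the arguments replaces $\Omega$ by a nonconstant multiple of it, to which Lemma~\ref{lem:liouville} no longer applies. We do not know how far condition (i) can be relaxed, or whether the remaining binomial coefficients can be replaced by an arbitrary integral ratio of factorials.

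Theorem~\ref{thm:lower} is only a lower bound, and the proof of Theorem~\ref{thm:schmidt} shows that coinciding saddle values may have to be counted separately. For \eqref{eq:franel} they are not, and there the coincidences come from the symmetry $k\mapsto n-k$. A general rule for these multiplicities would be a step towards a formula for the minimal order.

\begin{thebibliography}{99}

\bibitem{bls} A.~Bostan, P.~Lairez and B.~Salvy, Multiple binomial sums, \emph{J. Symbolic Comput.} 80 (2017), 351--386.

\bibitem{cs} M.~Chamberland and A.~Straub, Ap\'ery limits: experiments and proofs, \emph{Amer. Math. Monthly} 128 (2021), 811--824.

\bibitem{chen} S.~Chen, M.~Kauers, C.~Koutschan, X.~Li, R.-H.~Wang and Y.~Wang, Non-minimality of minimal telescopers explained by residues, arXiv:2502.03757.

\bibitem{chyzak} F.~Chyzak, \emph{The ABC of creative telescoping}, Habilitation thesis, 2014.

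\bibitem{ccggk} T.~Coates, A.~Corti, S.~Galkin, V.~Golyshev and A.~Kasprzyk, Mirror symmetry and Fano manifolds, arXiv:1212.1722.

\bibitem{deligne} P.~Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem{dvdk} J.~J.~Duistermaat and W.~van der Kallen, Constant terms in powers of a Laurent polynomial, \emph{Indag. Math.} 9 (1998), 221--231.

\bibitem{egorychev} G.~P.~Egorychev, \emph{Integral representation and the computation of combinatorial sums}, Amer. Math. Soc., 1984.

\bibitem{franel} J.~Franel, notes in \emph{L'interm\'ediaire des math\'ematiciens} 1 (1894), 45--47, and 2 (1895), 33--35.

\bibitem{vh} M.~van Hoeij, Submodule approach to creative telescoping, arXiv:2401.08455.

\bibitem{jd} Y.~Jin and H.~Dickinson, Ap\'ery sequences and Legendre transforms, \emph{J. Austral. Math. Soc. Ser. A} 68 (2000), 349--356.

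\bibitem{mcintosh} R.~J.~McIntosh, \emph{Asymptotic and arithmetic properties of recurrent sequences}, PhD thesis, University of California, Los Angeles, 1989.

\bibitem{mz} M.~Mohammed and D.~Zeilberger, Sharp upper bounds for the orders of the recurrences output by the Zeilberger and $q$-Zeilberger algorithms, \emph{J. Symbolic Comput.} 39 (2005), 201--207.

\bibitem{ps} P.~Paule and M.~Schorn, A Mathematica version of Zeilberger's algorithm for proving binomial coefficient identities, \emph{J. Symbolic Comput.} 20 (1995), 673--698.

\bibitem{aeqb} M.~Petkov\v sek, H.~S.~Wilf and D.~Zeilberger, \emph{$A=B$}, A~K~Peters, 1996.

\bibitem{popa} M.~Popa, Kodaira--Saito vanishing and applications, arXiv:1407.3294.

\bibitem{saito} M.~Saito, Modules de Hodge polarisables, \emph{Publ. Res. Inst. Math. Sci.} 24 (1988), 849--995.

\bibitem{schmidt} A.~L.~Schmidt, Legendre transforms and Ap\'ery's sequences, \emph{J. Austral. Math. Soc. Ser. A} 58 (1995), 358--375.

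\bibitem{schneider} C.~Schneider, Parameterized telescoping proves algebraic independence of sums, arXiv:0808.2596.

\bibitem{stoll} M.~Stoll, Bounds for the length of recurrence relations for convolutions of P-recursive sequences, \emph{European J. Combin.} 18 (1997), 707--712.

\bibitem{sz} A.~Straub and W.~Zudilin, Sums of powers of binomials, their Ap\'ery limits, and Franel's suspicions, arXiv:2112.09576.

\bibitem{wz} H.~S.~Wilf and D.~Zeilberger, An algorithmic proof theory for hypergeometric (ordinary and ``$q$'') multisum/integral identities, \emph{Invent. Math.} 108 (1992), 575--633.

\end{thebibliography}

\end{document}
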